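\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}

\newcommand{\bbC}{\mathbb C}
\newcommand{\bbG}{\mathbb G}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bfH}{\mathbf H}
\newcommand{\sD}{\mathscr D}
\newcommand{\sE}{\mathscr E}
\newcommand{\sF}{\mathscr F}
\newcommand{\sL}{\mathscr L}
\newcommand{\sM}{\mathscr M}
\newcommand{\sN}{\mathscr N}
\newcommand{\sO}{\mathscr O}
\newcommand{\sP}{\mathscr P}
\newcommand{\frg}{\mathfrak g}
\newcommand{\frs}{\mathfrak s}
\newcommand{\frsp}{\mathfrak{sp}}
\newcommand{\Ad}{\mathscr{A}\!d}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\cc}{cc}
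\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\at}{at}
\DeclareMathOperator{\FM}{FM}

\begin{document}

\title{Characteristic cycles and the Hodge level of Weyl group orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kr\"amer has realized the Weyl group orbits of weights for the universal cover of a convolution Tannaka group by conic Lagrangian cycles. For Hodge modules on any abelian variety we give a sharp bound for the dimension of the subvarieties below these cycles. It yields a necessary and sufficient criterion for a subvariety with trivial stabilizer to be a sum, and the finiteness of the set of summands up to translation. We also prove that the Lie algebra attached to any irreducible symmetric theta divisor is simple, and we determine it in all dimensions when the abelian variety is Hodge generic.
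\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Convolution attaches a reductive group to every subvariety of an abelian variety. To use this group one has to turn representations back into geometry. The main theorem of Kr\"amer's paper~\cite{K2} does so on the level of characteristic cycles, but gives no control over the dimension of the subvarieties that it produces. In this paper we supply this control by Hodge theory.

\medskip

Let $A$ be a complex abelian variety of dimension $g$; subvarieties are always irreducible. A semisimple holonomic $\sD_A$-module $\sM$ generates under convolution, modulo modules of Euler characteristic zero, a tensor category with an equivalence
\[
 \omega:\quad \langle\sM\rangle\;\stackrel{\sim}{\longrightarrow}\;\Rep(G)
\]
for a reductive group $G=G(\sM)$, see~\cite{KW1,K1}. The basic example is the intersection module $\delta_Z$ of a subvariety $Z\subset A$. After a direct image by an isogeny, $G$ is connected. Let $\widehat G\to G$ be a connected cover of degree $e$. To $W\in\Rep(\widehat G)$ Kr\"amer attaches the conic Lagrangian cycle
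\[
 \Lambda_W\;=\;\cc(\Psi^eW),
\]
where $\Psi^e$ is the Adams operation and $\cc$ the clean characteristic cycle. He shows that these cycles are compatible with tensor constructions and become effective after a further isogeny~\cite[sect.~2.3]{K2}. They are then sums of conormal varieties, grouped according to the Weyl group orbits of weights in $W$. The difficulty of bounding the dimension of the underlying subvarieties is pointed out in~\cite[sect.~4.1]{K2}.

Suppose now that $\sM$ underlies a polarizable complex Hodge module, as do all the $\delta_Z$. As in the work of Kr\"amer, Lehn and Maculan~\cite{KLM}, the Hodge decomposition gives a semisimple element
\[
 \mu\;\in\;\frs\;=\;[\frg,\frg],\qquad \frg=\Lie(G).
\]
We define the {\em level} $\ell(W)$ of a representation of $\frs$ to be the difference between the largest and the smallest eigenvalue of $\mu$ on it. For an irreducible representation of highest weight $\lambda$ and $\mu$ dominant, this is $\langle\lambda-w_0\lambda,\mu\rangle$.

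\begin{introthm}[= \ref{thm:dim}]\label{A}
For any irreducible $W\in\Rep(\widehat G)$, the cycle $\Lambda_W$ is after an isogeny a sum of conormal varieties to subvarieties $X\subset A$ with
\[
 \dim X\;\le\;\ell(W).
\]
\end{introthm}

There is no assumption on $A$, on singularities, on multiplicities or on Gauss maps. Equality is attained for $W=\omega(\delta_Z)$ whenever $Z$ has trivial stabilizer, and more generally for all the representations $W_i$ in the next theorem. For the proof we observe that $\End(W)$ is realized by a Hodge module even if $W$ is not. The powers of an Atiyah class lie in successive steps of its Hodge filtration, and their traces compute the dimensions in question.

As a first application we solve the motivating problem of~\cite{K2}, which is to recognize sums of subvarieties.

\begin{introthm}[= \ref{thm:sum}, \ref{cor:finite}]\label{B}
Let $Z\subset A$ be a subvariety with trivial stabilizer, and let $\frs$ be the derived Lie algebra of $G(\delta_Z)$. For positive integers with $d_1+\cdots+d_r=\dim Z$, the following are equivalent:
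\begin{enumerate}
\item $Z=X_1+\cdots+X_r$ for subvarieties $X_i\subset A$ of dimension $d_i$.
\item $\omega(\delta_Z)\subset W_1\otimes\cdots\otimes W_r$ for irreducible $\frs$-modules $W_i$ of level $d_i$.
\end{enumerate}
In {\rm(1)} the map $G(\bigoplus_i\delta_{X_i})\to G(\delta_Z)$ induces an isomorphism of derived Lie algebras. Up to translation of the summands there are only finitely many such decompositions.
\end{introthm}

The result of~\cite[sect.~5.4]{K2} is a necessary condition for geometrically nondegenerate summands. The statement on Lie algebras is expected in~\cite[sect.~5.3]{K2} and was known when the Gauss map of the characteristic variety is finite~\cite{K3}. Since the level is additive on highest weights, we obtain:

\begin{introcor}[= \ref{cor:simple}]\label{C}
If $Z$ has positive dimension and trivial stabilizer and is not a sum of two positive-dimensional subvarieties, then $\frs$ is simple and $\omega(\delta_Z)$ is a fundamental representation.
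\end{introcor}

Earlier criteria for simplicity apply to certain divisors~\cite[sect.~6.2]{K2}, to smooth subvarieties with ample normal bundle~\cite{JKLM}, and to singular subvarieties under conditions on the characteristic cycle and its Gauss map~\cite{KM}. Related Tannakian methods are used in Chen's work on generic vanishing subschemes~\cite{Ch}. For theta divisors on principally polarized abelian varieties (ppav's) we need not exclude sums. This answers a question raised in the introduction of~\cite{K2}:

\begin{introthm}[= \ref{thm:theta}]\label{D}
For every indecomposable ppav $(A,\Theta)$ with $g\ge2$, the derived Lie algebra of $G(\delta_\Theta)$ is simple and $\omega(\delta_\Theta)$ is a fundamental representation.
\end{introthm}

Theorem~\ref{A} also shows that the cycle attached to a fake Jacobian in~\cite{K2} lies over a curve, see proposition~\ref{prop:wedge}; for genus five compare~\cite{Po}. Our last result determines the group itself. We call a ppav {\em Hodge generic} if its Hodge group is the full symplectic group.

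\begin{introthm}[= \ref{thm:generic}]\label{E}
Let $(A,\Theta)$ be a Hodge generic ppav with $\Theta=-\Theta$ which is neither a Jacobian nor the intermediate Jacobian of a smooth cubic threefold. Then for $U=\omega(\delta_\Theta)$ we have
\[
 G(\delta_\Theta)^\circ\;=\;
 \begin{cases} Sp(U)&\text{if $g$ is even},\\ SO(U)&\text{if $g$ is odd}.\end{cases}
\]
\end{introthm}

This conclusion was known for smooth theta divisors~\cite{KW2,K1} and, under numerical conditions, for those with ordinary double points~\cite{K2}. Here the singularities are arbitrary; for instance the theorem applies to the very general Prym variety of any dimension $g\ge4$. We have not been able to remove the hypothesis on the Hodge group. It is used only in section~\ref{sec:generic}.

\section{The level of a representation}

We first relate the level to the Hodge filtration and to supports. A module is called {\em negligible} if its Euler characteristic vanishes, and a semisimple module is {\em clean} if it has no nonzero negligible summand.

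\subsection{Hodge modules}

By a Hodge module we mean a finite direct sum of polarizable complex Hodge modules, viewed as a filtered right $\sD_A$-module $(\sN,F)$. The filtration on the unit $\delta_0$ starts in degree zero. We use the following facts from Saito's theory~\cite{Sa1}, see also~\cite{PS,PPS}.

\begin{enumerate}
\item[(H1)] The $\sD_A$-module $\sN$ is semisimple. Each simple summand underlies a Hodge module, whose filtration is unique up to an arbitrary shift. Any $\sD_A$-linear map of Hodge modules is a sum of homogeneous components, which are morphisms of Hodge modules after a twist.
\item[(H2)] In the filtered derived category, a convolution of Hodge modules is a direct sum of shifted Hodge modules. Those in nonzero degrees are negligible~\cite{KW1}.
\item[(H3)] For a unitary flat line bundle $L$ there is a Hodge decomposition
\[
 H^i(A,\DR(\sN\otimes L))\;=\;\textstyle\bigoplus_p H^i(A,\gr^F_p\DR(\sN)\otimes L),
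\]
compatible with the K\"unneth formula. Passing to the dual Hodge module dualizes the complexes $\gr^F_p\DR(\sN)$ and reverses their order.
\item[(H4)] If $\sN$ is simple, the first nonzero step $S(\sN)$ of its filtration is a torsion-free sheaf on $\Supp\sN$. It is also the first nonzero complex $\gr_p^F\DR(\sN)$.
\end{enumerate}

We also recall three facts from~\cite{K1}, see~\cite[sect.~2.2, 5.1, 5.3]{K2}. For sufficiently divisible $m$ we have $G([m]_*\sM)=G(\sM)^\circ$, and $[m]_*$ corresponds to restriction. One-dimensional representations correspond to modules $\delta_a$ for points $a\in A$. If $Z$ has trivial stabilizer, then its conormal variety $\Lambda_Z$ occurs in $\cc(\delta_Z)$ and $\omega(\delta_Z)$ is irreducible under the connected component.

\subsection{The Hodge cocharacter}\label{sec:cochar}

Fix a Hodge module $\sM$ and let $G,\frg,\frs$ be as in the introduction. For very general unitary $L$ we take the fiber functor
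\[
 \omega(\sN)\;=\;H^0(A,\DR(\sN\otimes L))\;=\;\textstyle\bigoplus_p\omega(\sN)_p,
 \qquad \dim\omega(\sN)_p=\chi(\gr_p^F\DR(\sN)).
\]
Let $D$ act on $\omega(\sN)_p$ by $-p$. By (H1) and (H2), a $G$-equivariant map between tensor products of such spaces that commutes with $D$ is induced by a morphism between the convolutions in the filtered derived category.

By (H1) the one-parameter group generated by $D$ preserves the spaces of $G$-invariant tensors, so it normalizes $G$; compare~\cite[th.~C]{KLM}. It acts trivially on the central torus of $G^\circ$. Hence there is a unique $\mu\in\frs$ such that $D-\mu$ commutes with $\frg$. This element is semisimple with integral eigenvalues on $\frg$, so the levels of irreducible representations are integers. It is unchanged by $[m]_*$ and compatible with enlarging $\sM$. If $\omega(\sN)$ is irreducible under $\frs$, then $D-\mu$ acts on it by a scalar.

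\begin{lem}\label{lem:level}
Let $\sN\in\langle\sM\rangle$ be a simple Hodge module that is not negligible.
\begin{enumerate}
\item The smallest $p$ with $F_p\sN\ne0$ is also the smallest $p$ with $\omega(\sN)_p\neq0$.
\item If $\omega(\sN)$ is irreducible under $\frs$, then $\ell(\omega(\sN))\ge\dim\Supp\sN$, with equality for $\sN=\delta_Z$.
\end{enumerate}
Moreover, every nontrivial irreducible $\frs$-module has positive level.
\end{lem}

{\em Proof.} By Schnell's theorem on simple holonomic modules~\cite[sect.~2, 5]{Sc}, for $i>0$ the flat line bundles $L$ with $H^i(A,\DR(\sN\otimes L))\ne0$ form a finite union of linear subvarieties of codimension $\ge2i+2$. A linear subvariety of codimension $2c$ meets the unitary locus $\widehat A=\mathrm{Pic}^0(A)$ in codimension $c$ or not at all. So by (H3), the locus where $H^i(A,S(\sN)\otimes L)\neq0$ has codimension $>i$ in $\widehat A$. Thus $S(\sN)$ is $M$-regular, hence continuously globally generated~\cite[prop.~2.13]{PP}. Therefore $\chi(S(\sN))>0$, which is (1).

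On a dense open subset of its support, $\sN$ comes from a variation of Hodge structure, say of level $k$. On this subset the first and last nonzero complexes $\gr^F_p\DR(\sN)$ are $k+\dim\Supp\sN$ steps apart. By (H4) and duality they are also the first and last ones on all of $A$. Both have nonzero Euler characteristic, by (1) for $\sN$ and its dual. This gives (2).

For the last claim we may assume $G$ connected. A simple ideal of $\frg$ is then an irreducible representation of dimension $>1$, so the corresponding module has positive-dimensional support. By (2) the component of $\mu$ in this ideal is nonzero, and the claim follows. \qed

\section{The dimension of Weyl group orbits}

Put $V=H^0(A,\Omega^1_A)$, so that $T^*A=A\times V$. We describe the cycles $\Lambda_W$ by vector bundles on the dual abelian variety and then differentiate these bundles along $V$.

\subsection{Weights as generic points}\label{sec:weights}

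Let $K$ be an algebraic closure of $\bbC(V)$. For $z\in A(K)$, let $\dim z$ be the dimension of the closure of its image in $A$. Each $v\in V$ defines a derivation $\partial_v$ of $K$, and $\dim z$ is the dimension of the $K$-span of the vectors
\[
 \partial_vz\;\in\;\Lie(A)\otimes K\;=\;H^1(\widehat A_K,\sO).
\]
If a conormal variety $\Lambda_X$ dominates $V$, its geometric generic fiber is a finite subset of $A(K)$, each of whose points has closure $X$.

For a Hodge module $\sN$, the graded sheaf $\gr^F\sN$ on $A\times V$ restricts to a sheaf of finite length on $A_K$. Its cycle is the generic fiber of $\cc(\sN)$, and it vanishes for negligible $\sN$. By Laumon's formula for filtered direct images~\cite[th.~2.4]{PS}, the functor $\gr^F$ turns convolution into convolution relative to $V$. It applies to any $\sD_A$-linear map of Hodge modules, one homogeneous component at a time. So we get a tensor functor from $\Rep(G)$ to sheaves of finite length on $A_K$ under convolution.

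All these sheaves are supported on a finitely generated subgroup $\Gamma\subset A(K)$. In logarithmic coordinates, such a sheaf is a $\Gamma$-graded vector space with $g$ commuting nilpotent endomorphisms of degree zero. This is the same as a representation of
\[
 \Pi\;=\;\Hom(\Gamma,\bbG_m)\times\bbG_a^g
\]
over $K$. Since $K$ is algebraically closed, our functor comes from a homomorphism $\rho:\Pi\to G_K$.

From now on in this section we replace $\sM$ by $[m]_*\sM$, with $m$ chosen so that $G$ is connected and $\Gamma$ is torsion-free. Let $\widehat G\to G$ be a connected cover of degree $e$. Then $\rho$ lifts to $\widehat G_K$ after passing to a connected finite cover of $\Pi$. This amounts to replacing $\Gamma$ by an overlattice of finite index, which again embeds in the divisible group $A(K)$. We fix such a lift. Each $W\in\Rep(\widehat G)$ now gives a sheaf $\sF(W)$ of finite length on $A_K$, and a vector bundle
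\[
 \sE(W)\;=\;\FM(\sF(W))\;=\;\textstyle\bigoplus_{z}\sE(W)_z
\]
on $\widehat A_K$, where $\FM$ is the Fourier--Mukai transform. Here $z$ runs over $\Supp\sF(W)$, and $\sE(W)_z$ is an iterated extension of copies of the line bundle $\sP_z$ defined by $z$. These are the bundles associated with a $\widehat G$-torsor $\sE$ on $\widehat A_K$.

The points $z$ are the weights of the torus $\Hom(\Gamma,\bbG_m)$ in $W$. Hence the generic fiber of $\Lambda_W=\cc(\Psi^eW)$ is the image of the cycle of $\sF(W)$ under $[e]$. Up to this point we have only rephrased the dictionary of~\cite{K2}.

\subsection{Atiyah classes}\label{sec:atiyah}

Let $\Phi(\sN)$ be the Fourier--Mukai transform of $\gr^F\sN$ relative to $V$. It is a graded perfect complex on $\widehat A\times V$, linear forms on $V$ having degree one, and $\Phi$ turns convolution into tensor product. As $V$ is affine,
\begin{equation}\label{eq:degree}
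 H^j(\widehat A\times V,\Phi(\sN))_p\;=\;H^j(\widehat A,\FM(\gr_p^F\sN)).
\end{equation}
For $v\in V$ let $\at_v$ denote the Atiyah class contracted with the vector field $\partial_v$. On graded complexes it has degree $-1$, since $\partial_v$ does.

Let $\Ad$ be the clean summand of $\sM*\sM^\vee$ with $\omega(\Ad)=\frg$. Choose a $G$-equivariant projection $\End(\omega(\sM))\to\frg$ commuting with $D$. By section~\ref{sec:cochar}, this projection and the coevaluation come from filtered morphisms. So we can form the composite
\[
 \sO\;\longrightarrow\;\Phi(\sM)\otimes\Phi(\sM^\vee)
 \;\xrightarrow{\at_v\otimes1}\;\Phi(\sM)\otimes\Phi(\sM^\vee)[1]
 \;\longrightarrow\;\Phi(\Ad)[1].
\]
It is a class
\[
 \alpha_v\;\in\;H^1(\widehat A\times V,\Phi(\Ad))_{-1}
\]
which depends linearly on $v$.

\begin{lem}\label{lem:atiyah}
For any $W\in\Rep(\widehat G)$, the map $\frg\to\End(W)$ sends the restriction of $\alpha_v$ to $\widehat A_K$ to the class $\at_v(\sE(W))$.
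\end{lem}

{\em Proof.} The torsor $\sE$ has an Atiyah class $\at_v(\sE)\in H^1(\widehat A_K,\sE(\frg))$, which induces those of all associated bundles. One of these bundles is the restriction of $\Phi(\sM)$. Projecting its Atiyah class back to $\sE(\frg)$ shows that $\alpha_v$ restricts to $\at_v(\sE)$. \qed

\subsection{The bound}

The torsor $\sE$ is only defined over $K$, but its Atiyah class extends over all of $V$. We can therefore bound it by the Hodge filtration.

\begin{thm}\label{thm:dim}
Let $W\in\Rep(\widehat G)$ be irreducible. Then $\dim z\le\ell(W)$ for every $z\in\Supp\sF(W)$. Equivalently, every component $\Lambda_X$ of $\Lambda_W$ has $\dim X\le\ell(W)$.
\end{thm}

{\em Proof.} The representation $\End(W)$ descends to $G$, so $\End(W)=\omega(\sN)$ for a clean module $\sN$. The eigenvalues of $\mu$ on it are integers between $-\ell(W)$ and $\ell(W)$. Shifting the filtration on each simple summand, we make $\sN$ a Hodge module with $D=\mu$ on $\omega(\sN)$. By lemma~\ref{lem:level}(1),
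\begin{equation}\label{eq:vanish}
 \gr^F_p\sN\;=\;0\quad\text{for}\quad p<-\ell(W).
\end{equation}
Put $j=\ell(W)+1$. The product map $\frg^{\otimes j}\to\End(W)$ is $G$-equivariant and commutes with $D$. It thus gives a morphism $\Phi(\Ad)^{\otimes j}\to\Phi(\sN)$ of degree zero. For $v_1,\dots,v_j\in V$ we obtain
\[
 \alpha_{v_1}\cdots\alpha_{v_j}\;\in\;H^j(\widehat A\times V,\Phi(\sN))_{-j},
\]
and this group vanishes by~\eqref{eq:degree} and~\eqref{eq:vanish}. Restricting to $\widehat A_K$, we get from lemma~\ref{lem:atiyah} that
\[
 \at_{v_1}\circ\cdots\circ\at_{v_j}\;=\;0\quad\text{in}\quad\Ext^j(\sE(W),\sE(W)).
\]
The same then holds for the direct summand $\sE(W)_z$. Traces of products of Atiyah classes are additive in exact sequences, and $\at_v(\sP_z)=\pm\partial_vz$. Taking the trace on $\sE(W)_z$ therefore gives
\[
 \mathrm{rk}(\sE(W)_z)\cdot\partial_{v_1}z\wedge\cdots\wedge\partial_{v_j}z\;=\;0
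 \quad\text{in}\quad H^j(\widehat A_K,\sO)=\Alt^j(\Lie(A))\otimes K.
\]
As the $v_i$ were arbitrary, $\dim z<j$. \qed

\section{Summands of subvarieties}

In this section $Z\subset A$ is a subvariety of positive dimension with trivial stabilizer, and $\frs$ is the derived Lie algebra of $G(\delta_Z)$. Then $U=\omega(\delta_Z)$ is a faithful irreducible $\frs$-module, with $\ell(U)=\dim Z$ by lemma~\ref{lem:level}.

\subsection{The criterion}

\begin{thm}\label{thm:sum}
Let $d_1,\dots,d_r$ be positive integers with sum $\dim Z$. Then $Z$ is a sum of subvarieties $X_i$ of dimension $d_i$ if and only if $U$ embeds in a tensor product of irreducible $\frs$-modules $W_i$ of level $d_i$. For any such $X_i$, the derived Lie algebra of $G(\bigoplus_i\delta_{X_i})$ maps isomorphically onto $\frs$, and one can take $W_i=\omega(\delta_{X_i})$.
\end{thm}

{\em Proof.} Suppose that $U\subset W_1\otimes\cdots\otimes W_r$. Apply section~\ref{sec:weights} to $[m]_*\delta_Z$, taking for $\widehat G$ the product of the central torus and the simply connected group of $\frs$. After twisting $W_1$ by a character, the inclusion is $\widehat G$-equivariant. So $\sF(U)$ is a summand of the convolution of the $\sF(W_i)$. For a point $z\in A(K)$ of the generic fiber of $\Lambda_Z$ we get
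\[
 mz\;=\;w_1+\cdots+w_r\quad\text{with}\quad w_i\in\Supp\sF(W_i).
\]
Choose $z_i\in A(K)$ with $mz_i=w_i$ and $z=z_1+\cdots+z_r$, and let $X_i$ be the closure of $z_i$. Then $Z\subset X_1+\cdots+X_r$, while $\dim X_i\le d_i$ by theorem~\ref{thm:dim}. Since the $d_i$ add up to $\dim Z$, equality holds everywhere.

Conversely, let $Z=X_1+\cdots+X_r$ with $\dim X_i=d_i$. The $X_i$ have trivial stabilizer, and their addition morphism is generically finite. So $\delta_Z$ is a summand of $\delta_{X_1}*\cdots*\delta_{X_r}$, and $G(\bigoplus_i\delta_{X_i})$ surjects onto $G(\delta_Z)$. Write its derived Lie algebra as $\frs\oplus\mathfrak k$, and accordingly $\omega(\delta_{X_i})=W_i\boxtimes W_i'$. Then $U\subset W_1\otimes\cdots\otimes W_r$, and lemma~\ref{lem:level} gives
\[
 \dim Z\;=\;\ell(U)\;\le\;\sum_i\ell(W_i)\;=\;\sum_i\bigl(d_i-\ell(W_i')\bigr)\;=\;\dim Z-\sum_i\ell(W_i').
\]
Hence all $W_i'$ have level zero, and they are trivial by the same lemma. Since their sum is a faithful $\mathfrak k$-module, $\mathfrak k=0$. \qed

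\subsection{Finiteness and simplicity}

\begin{cor}\label{cor:finite}
Up to translation, only finitely many subvarieties occur in decompositions $Z=X_1+\cdots+X_r$ with $\sum_i\dim X_i=\dim Z$.
\end{cor}

{\em Proof.} Each summand $X$ gives an irreducible $\frs$-module $\omega(\delta_X)$ of level at most $\dim Z$. The level is additive on highest weights and positive on fundamental ones, so there are finitely many such modules. Suppose that $X$ and $X'$ give the same one. Let $\widetilde G$ be the Tannaka group of the sum of the intersection modules of all summands in the two decompositions. By theorem~\ref{thm:sum} its derived Lie algebra is again $\frs$. Then $\Hom_\frs(\omega(\delta_X),\omega(\delta_{X'}))$ is a one-dimensional representation of $\widetilde G$. It corresponds to some $\delta_a$, and $\delta_{X'}\simeq\delta_X*\delta_a$. \qed

\begin{cor}\label{cor:simple}
If $Z$ is not a sum of two positive-dimensional subvarieties, then $\frs$ is simple and $U$ is fundamental.
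\end{cor}

{\em Proof.} If the highest weight of $U$ were a sum of two nonzero dominant weights, theorem~\ref{thm:sum} would apply to the two corresponding modules. So it is fundamental, and $\frs$ is simple because $U$ is faithful. \qed

\section{Almost simplicity for theta divisors}

Let $(A,\Theta)$ be an indecomposable ppav of dimension $g=n+1\ge2$. Translation does not change $\frs$ and its module $U=\omega(\delta_\Theta)$~\cite[sect.~4.3]{K2}, so we take $\Theta$ symmetric. Then $U$ is symplectic for even $g$ and orthogonal for odd $g$~\cite[lemma~2.1]{KW2}, and $\frg=\frs$. By~\cite{EL} the theta divisor is normal with rational singularities. Hence $S(\delta_\Theta)=\sO_\Theta(\Theta)$, a sheaf of Euler characteristic one. Thus $\ell(U)=n$, and the top eigenspace of $\mu$ on $U$ is a line. For $\mu$ dominant it is the highest weight line.

\subsection{Factoring the theta function}

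\begin{thm}\label{thm:theta}
The Lie algebra $\frs$ is simple and $U$ is fundamental.
\end{thm}

{\em Proof.} Otherwise the highest weight of $U$ is a sum of two nonzero dominant weights, and we write $U\subset W_1\otimes W_2$ accordingly. We use section~\ref{sec:weights} for $\sM=[m]_*\delta_\Theta$ and the universal cover $\widehat G$.

The Fourier--Mukai transform of $S(\sM)=[m]_*\sO_\Theta(\Theta)$ agrees outside a finite set with a line bundle $\sL$. So the inclusion $S(\sM)\subset\gr^F\sM$ induces a map
\[
 u:\quad\sL\;\longrightarrow\;\sE(U)
\]
on $\widehat A_K$. Let $z$ be a point of the generic fiber of $\Lambda_\Theta$. Since $[m]$ is birational on $\Theta$, the sheaf $\sF(U)$ has length one at $mz$. The component $u_z:\sL\to\sP_{mz}$ of $u$ is given at a point $L$ by evaluating the section of $\sO_A(\Theta)\otimes L^m$ at $z$. Its divisor is thus the preimage of a theta divisor under $[m]$. This preimage is normal and ample, hence integral.

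The Cartan square in $U\otimes U$ contains the top eigenspace of $\mu$. By lemma~\ref{lem:level}(1), the projection to its complement therefore kills the first step of the Hodge filtration. So $u\otimes u$ takes values in the Cartan square. By Kostant's theorem~\cite{Li} this means that $u$ takes values in the cone of highest weight vectors. In particular it factors through $\sL_1\otimes\sL_2$ for saturated line subsheaves $\sL_i\subset\sE(W_i)$ which are generically spanned by highest weight vectors.

Let $f\in U_K^*$ be the projection to the line of weight $mz$ for the torus in $\Pi$. The Cartan product $W_1^*\otimes W_2^*\to U^*$ is surjective and has no zero divisors. Hence $f=f_1f_2$, where each $f_i$ spans a one-dimensional weight space for this torus. So the $f_i$ are eigenvectors of $\Pi$ and define maps $\sE(W_i)\to\sP_{z_i}$, and $u_z$ factors as
\[
 \sL\;\longrightarrow\;\sL_1\otimes\sL_2\;\longrightarrow\;\sP_{z_1}\otimes\sP_{z_2}.
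\]
As its divisor is integral, one of the maps $\sL_i\to\sP_{z_i}$ is an isomorphism, say for $i=2$. The Fourier--Mukai transform is fully faithful, so $\sL_2$ comes from a $\Pi$-stable line $l\subset W_{2,K}$ in the cone of highest weight vectors.

The stabilizer $P$ of $l$ is a proper parabolic subgroup. The highest weight lines of $U_K$ inside $W_1\otimes l$ form one $P$-orbit, and their span $U'$ is the top eigenspace of a cocharacter defining $P$. So $U'$ is isotropic for the invariant form. On the other hand $U'$ is $\Pi$-stable and $u$ takes values in the associated subbundle. Since $u_z$ and $u_{-z}$ are nonzero, $U'$ contains the weight lines of $mz$ and $-mz$. These pair nontrivially, a contradiction. \qed

\subsection{Exterior powers}

Suppose that $\frs$ is classical with standard module $W$ of dimension $N$, and that $U$ is not a spin or half-spin module. Then $U$ is the highest constituent of $\Alt^kW$ for some $k\le N/2$. Let $m_1\ge\cdots\ge m_N$ be the eigenvalues of $\mu$ on $W$. We have
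\begin{equation}\label{eq:wedge}
 n\;=\;\ell(U)\;=\;\sum_{i=1}^k\,(m_i-m_{N+1-i}).
\end{equation}
Here $m_k>m_{k+1}$, because the top eigenspace of $U$ is a line. So all terms of the sum are positive integers.

\begin{prop}\label{prop:wedge}
We have $k\le n$, and if $k=n$ then $(A,\Theta)$ is a Jacobian.
\end{prop}

{\em Proof.} The inequality follows from~\eqref{eq:wedge}. If $k=n$, then $\ell(W)=1$ and $U\subset W^{\otimes n}$. So $\Theta$ is a sum of $n$ curves by theorem~\ref{thm:sum}. By Schreieder's theorem~\cite{Sr}, an irreducible theta divisor is the sum of a curve and a subvariety of codimension two only on a Jacobian. \qed

\medskip

The case $k=n$ includes the fake Jacobians of~\cite[sect.~4.1]{K2}.

\section{Hodge generic theta divisors}\label{sec:generic}

We keep the above notation and assume that $(A,\Theta)$ is Hodge generic, with $n\ge3$. In particular $A$ is simple. We shall find a copy of $\frsp_{2n}$ in $\frs$ by viewing cohomology as a module over an exterior algebra, in the spirit of~\cite{GL,LP}.

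\subsection{A subgroup from cohomology}\label{sec:subgroup}

Put $H=H^1(A,\bbC)$ and $E=H^\bullet(A,\bbC)$, and let $\theta\in E$ be the class of $\Theta$. Fix a curve $C\subset A$. For $\sN\in\langle\delta_\Theta\oplus\delta_C\rangle$ consider the graded $E$-module
\[
 \bfH(\sN)\;=\;H^\bullet(A,\DR(\sN)).
\]
Convolution corresponds to the tensor product, with $H$ acting by the Leibniz rule. For $0\ne\eta\in H^{0,1}$ and a graded $E$-module $Q$, let $\omega_\eta(Q)$ be the cohomology of the complex $(Q,\eta)$.

The complex $(\bfH(\sN),\eta)$ is exact outside degree zero. Indeed, its cohomology is the second page of a functorial spectral sequence converging to the cohomology of $\sN$ twisted by the character $\exp(s\eta)$, for a formal parameter $s$. For the direct image of the constant sheaf from a smooth projective variety, this sequence degenerates by the $\partial\bar\partial$-lemma as in~\cite{GL}. So it degenerates for the direct summand $\sN$. The abutment vanishes in nonzero degrees, since on a simple abelian variety the corresponding cohomology support loci are finite~\cite{Sc}.

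From now on we use the fiber functor $\omega=\omega_\eta\circ\bfH$ for a fixed $\eta$. As $\eta$ preserves the index $p$ in (H3), this functor is again graded, with pieces of dimension $\chi(\gr_p^F\DR(\sN))$. So it defines the same levels as before.

For a Hodge module $\sN$, the algebra of $E$-linear endomorphisms of $\bfH(\sN)$ of degree zero is semisimple. To see this, note that it commutes with the Lefschetz $\mathfrak{sl}_2$ of $\theta$. It is also stable under conjugation by the Weil operator and under adjoints for the Poincar\'e pairing. Hence it is stable under adjoints for the positive definite Hodge--Riemann form.

Now enlarge our category by allowing all maps $\omega(\sN)\to\omega(\sN')$ that are induced by $E$-linear maps $\bfH(\sN)\to\bfH(\sN')$ of degree zero. After splitting idempotents we get a semisimple Tannakian category. Its group is a reductive subgroup
\[
 G_0\;\subset\;G(\delta_\Theta\oplus\delta_C),
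\]
normalized by the one-parameter group of $D$. If $Q$ is an indecomposable summand of some $\bfH(\sN)$, then $\omega_\eta(Q)$ is zero or an irreducible representation of $G_0$. In the latter case it determines $Q$ up to isomorphism.

Let $R=\eta^\perp/\bbC\eta$, a symplectic space of dimension $2n$. We write $R_d\subset\Alt^dR$ for the $d$-th fundamental module of $\frsp(R)$, and $\mu_0\in\frsp(R)$ for the element acting by $\frac12$ on classes of type $(1,0)$ and by $-\frac12$ on those of type $(0,1)$. For $1\le d\le n$ consider the cyclic $E$-module
\[
 E_d\;=\;\bigl(E/\mathrm{Ann}(\theta^{g-d})\bigr)[d].
\]

\begin{prop}\label{prop:sp}
The Lie algebra of $G_0$ has an ideal $\frsp(R)$ which commutes with $D-\mu_0$, and $\omega_\eta(E_d)=R_d$. Under the resulting embedding $\frsp(R)\hookrightarrow\frs$, the top line of $U$ is the highest weight line of a copy of $R_n$.
\end{prop}

{\em Proof.} Let $Y\subset A$ be a subvariety of dimension $d$ and codimension $c$. Restriction and the Gysin map are mutually dual $E$-linear maps
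\[
 E[d]\;\stackrel{a}{\longrightarrow}\;\bfH(\delta_Y)\;\stackrel{b}{\longrightarrow}\;E[d+2c].
\]
Their composite is multiplication by $[Y]$, a nonzero multiple of $\theta^c$. The image of $b$ is a rational Hodge substructure with types $(i,j)$ only for $i,j\ge c$. As $A$ is Hodge generic, it is a sum of Lefschetz components, so it lies in $\theta^cE$. Thus $\mathrm{im}(b)=\mathrm{im}(ba)$ and dually $\ker(a)=\ker(ba)$. Therefore $E_d$ is a direct summand of $\bfH(\delta_Y)$. We use this for $Y=C$ and $Y=\Theta$. The same argument for the addition map $C^d\to A$ shows that $E_d$ is the direct summand of $E_1^{\otimes d}$ generated by $1\otimes\cdots\otimes1$.

We have $E_1=\bbC[1]\oplus H\oplus\bbC[-1]$ and $\omega_\eta(E_1)=R$. Let $G_1$ be the image of $G_0$ in $Gl(R)$. It is irreducible because $E_1$ is cyclic, and it lies in $Sp(R)$ by the self-duality of $E_1$. The stabilizer of $\eta$ in $Sp(H)$ acts compatibly on $E$ and $E_1$. So it preserves the spaces of tensors that define $G_1$. It surjects onto $Sp(R)$, so $G_1$ is normal in $Sp(R)$ and hence equal to it. This gives the ideal, and $D-\mu_0$ commutes with it because it is a scalar on $R$.

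Since $1\in E_1$ has odd degree, $\omega_\eta(E_d)$ is a subrepresentation of $\Alt^dR$, and it is irreducible or zero. It contains $\xi_1\wedge\cdots\wedge\xi_d$ for all $\xi_i\in H^{1,0}\cap\eta^\perp$. So it equals $R_d$. For $d=n$ such a nonzero vector has type $(n,0)$ and thus spans the top line of $U$. \qed

\medskip

In particular
\begin{equation}\label{eq:catalan}
 \dim U\;\ge\;\dim R_n\;=\;\frac1{g+1}\binom{2g}{g}.
\end{equation}
Some hypothesis on $A$ is needed here: Varley's fourfold has $\dim U=4$, see~\cite[sect.~6.4]{K2}.

\begin{lem}\label{lem:mult}
Let $\sN$ be a Hodge module in our category such that the $R_2$-isotypic part of $\omega(\sN)$ under $\frsp(R)$ is $R_2^{\oplus k}$. If $D-\mu_0$ is a scalar on this part, then $\dim\bfH^{-2}(\sN)\ge k$.
\end{lem}

{\em Proof.} It suffices to show that $G_0$ acts trivially on $\Hom_{\frsp(R)}(R_2,\omega(\sN))$, since then $E_2^{\oplus k}$ is a summand of $\bfH(\sN)$. An irreducible constituent of this space has the form $\omega_\eta(Q)$, where $Q$ is an indecomposable summand of $\bfH(\sN')$ for a simple clean $\sN'$. We may take $Q=\bigoplus_pQ_p$ to be stable under $D$, since a torus acting on a matrix algebra fixes a primitive idempotent. Our assumption and Schur's lemma then show that $\omega_\eta(Q)$ lies in a single index $p$.

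Let $p$ be the smallest or the largest index with $Q_p\ne0$. Multiplication by $\theta$ lowers the index by one, so by hard Lefschetz $Q_p$ lies entirely in degrees $\ge0$ or entirely in degrees $\le0$. Also $\bfH^{\pm g}(\sN')=0$. Thus $Q_p$ occupies at most $g$ consecutive degrees. If $\omega_\eta(Q_p)$ vanished, then $Q_p$ would have Euler characteristic zero and be exact for every nonzero element of $H^{0,1}$. We would get an exact complex with terms $Q_p^i\otimes\sO(i)$ on $\bbP^{g-1}$. This is impossible, as $g$ consecutive twists $\sO(i)$ are independent in the Grothendieck group. So the smallest and largest index agree. By hard Lefschetz $Q$ lies in degree zero, hence it is the trivial module. \qed

\subsection{The second Hodge number}

Let $h$ be the dimension of the second eigenspace of $\mu$ on $U$, with eigenvalue $\frac n2-1$. We compute it from a variant of the first Hodge ideal, which was applied to theta divisors in~\cite{MuP,MeP}.

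\begin{lem}\label{lem:second}
We have $h\le2^g-g-1$. If $g=5$, $h=20$ and $U$ is the adjoint module of $\frs$, then $\Theta$ has a point of multiplicity at least three.
\end{lem}

{\em Proof.} The module $\delta_\Theta$ embeds in $\sO_A(*\Theta)/\sO_A$, and its Hodge filtration is contained in the pole order filtration~\cite{Sa2}. So its first two graded pieces are
\[
 \sO_\Theta(\Theta)\quad\text{and}\quad I(2\Theta)/\sO_A(\Theta),
\]
for an ideal sheaf $I$ containing the local equations of $\Theta$ and their first derivatives. Hence $h=\chi(I(2\Theta))-g-1$. For general $L\in\widehat A$, (H3) and generic vanishing show that $I(2\Theta)\otimes L$ has no higher cohomology. The subscheme $\Sigma$ defined by $I$ therefore satisfies
\[
 h^0(\sO_\Sigma(2\Theta)\otimes L)\;=\;2^g-g-1-h,
\]
which proves the inequality.

In the special case this number is $6$. The representations $U$ and $\frg$ of $G(\delta_\Theta)$ differ by a character, so $\Ad$ is the intersection module of a translate of the theta divisor. Denote this translate again by $\Theta$. The filtration on $\Ad$ starts in degree $-2$. By~\eqref{eq:degree} and Mukai's equivalence, the classes of section~\ref{sec:atiyah} give a linear map
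\[
 \alpha:\quad V\;\longrightarrow\;\Ext^1_A\bigl(\bbC_0,\,I(2\Theta)/\sO_A(\Theta)\bigr)\;\simeq\;\Hom_A(\bbC_0,\sO_\Sigma).
\]
The last isomorphism holds because $\sO_\Theta$ has depth four at closed points.

This map is injective. Indeed, if $\alpha_v=0$, then lemma~\ref{lem:atiyah} and the trace computation in theorem~\ref{thm:dim} give $\partial_vz=0$ for $z$ in the generic fiber of $\Lambda_\Theta$. But $\dim z=g-1$, so the derivations killing $z$ are the multiples of the Euler vector field, and $v=0$.

So the socle of $\sO_{\Sigma,0}$ has dimension at least five, and in particular lies in the maximal ideal. Let $\sO_{\Sigma'}$ be the quotient of $\sO_\Sigma$ by this socle. Then $0\in\Sigma'$ and $h^0(\sO_{\Sigma'}(2\Theta)\otimes L)\le1$. For general $L$ the sections of $\sO_A(2\Theta)\otimes L$ separate tangent vectors at $0$, because the Kummer map is generically immersive. So $\sO_{\Sigma',0}=\bbC$. The maximal ideal of $\sO_{\Sigma,0}$ thus has square zero and dimension at least five, which forces $I_0=\mathfrak m_0^2$. Hence the local equation of $\Theta$ and all its first derivatives lie in $\mathfrak m_0^2$. \qed

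\subsection{The classification}

\begin{thm}\label{thm:generic}
A Hodge generic ppav is a Jacobian, or the intermediate Jacobian of a smooth cubic threefold, or it has $\frs=\frsp(U)$ for even $g$ and $\frs=\mathfrak{so}(U)$ for odd~$g$.
\end{thm}

{\em Proof.} Indecomposable ppav's with $g\le3$ are Jacobians, so let $n\ge3$. By theorem~\ref{thm:theta} the algebra $\frs$ is simple and $U$ is fundamental. By proposition~\ref{prop:sp} it contains $\frsp(R)$, which commutes with $\mu-\mu_0$. There are three cases.

\medskip

{\em Exterior powers.} In the situation of~\eqref{eq:wedge}, the case $k=1$ is the last alternative of the theorem, and $k=n$ gives a Jacobian by proposition~\ref{prop:wedge}. Suppose $1<k<n$. The top line of $U$ is $\Alt^kW'$ for a subspace $W'\subset W$ of dimension $k$. By proposition~\ref{prop:sp} the Siegel parabolic subalgebra $\mathfrak{gl}_n\oplus\mathfrak u\subset\frsp(R)$ preserves $W'$ and acts nontrivially on its determinant. As $k<n$, the subalgebra $\mathfrak{sl}_n$ kills $W'$, and so does $\mathfrak u=[\mathfrak{sl}_n,\mathfrak u]$. Thus $W$ contains an irreducible $\frsp(R)$-module whose highest weight is a positive multiple of that of $R_n$. We can choose it inside an eigenspace of $\mu-\mu_0$, so $\ell(W)\ge n$. This contradicts~\eqref{eq:wedge} since $k>1$.

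\medskip

{\em Spin modules.} Let $\frs=\mathfrak{so}(W)$ have rank $r$, and let $U$ have highest weight $(\frac12,\dots,\frac12)$. Write the dominant element $\mu$ as $(m_1,\dots,m_r)$. As $U$ is self-dual, $n=\sum_im_i$. The only nontrivial irreducible $\frsp(R)$-module of dimension $\le4n$ is $R$, and it occurs in the orthogonal module $W$ with even multiplicity. So $r\ge2n$.

The top eigenspace of $U$ is a line. In type $B$ this gives $m_r\ge1$ and $n\ge r$, which is impossible. In type $D$ it gives $m_{r-1}+m_r\ge1$ and $m_i\ge\frac12$ for $i<r$, so $n\ge r/2$. Then equality holds, $W=R\otimes\bbC^2$, and $\mu=\mu_0$. It follows that
\[
 \frs\;=\;\Sym^2R\;\oplus\;(\Alt^2R)^{\oplus3}
\]
has level two and contains $R_2$ three times. By lemma~\ref{lem:level} the simple module $\Ad$ has support of dimension at most two, so $\dim\bfH^{-2}(\Ad)\le1$. This contradicts lemma~\ref{lem:mult}.

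\medskip

{\em Exceptional algebras.} Let $U$ have highest weight $\varpi_k$. Its top eigenspace is a line, so $\mu-\varpi_k^\vee$ is dominant and
\[
 n_0\;:=\;2\langle\varpi_k,\varpi_k^\vee\rangle\;\le\;2\langle\varpi_k,\mu\rangle\;=\;n\;\le\;\mathrm{rk}(\frs).
\]
Here $n_0=n$ holds only for $\mu=\varpi_k^\vee$. As $n\ge3$, type $G_2$ does not occur. The inverse Cartan matrices leave the following self-dual modules:
\[
\begin{array}{|c||c|c|c|c|c|c|c|c|}\hline
\frs&F_4&F_4&E_6&E_7&E_7&E_7&E_8&E_8\\ \hline
\dim U&26&52&78&56&133&912&248&3875\\ \hline
n_0&4&4&4&3&4&7&4&8\\ \hline
\end{array}
\]
For $n=3,\dots,8$ the lower bounds~\eqref{eq:catalan} are $14,42,132,429,1430,4862$. This excludes the dimensions $26$, $912$ and $3875$. The module of dimension $56$ is symplectic, so $n$ is odd and hence $n=3$. Then $h=27$, contrary to lemma~\ref{lem:second}.

The four remaining modules are adjoint. They are orthogonal, so $n$ is even and hence $n=4$. For $F_4,E_6,E_7,E_8$ we then have $h=14,20,32,56$, and lemma~\ref{lem:second} excludes the last two. Moreover $U=\frs$ contains both $R_4$ and $\frsp(R)$, so $\dim U\ge42+36$, which excludes $F_4$. For $E_6$ the theta divisor has a point of multiplicity at least three by lemma~\ref{lem:second}. By Casalaina-Martin's theorem~\cite{CM}, an indecomposable ppav of dimension five with such a point is a hyperelliptic Jacobian or the intermediate Jacobian of a smooth cubic threefold. \qed

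\end{document}
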